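\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title[Neumann eigenfunctions of convex planar domains]{Sharp concentration bounds for Neumann eigenfunctions of arbitrary convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Neumann eigenfunctions and spectral clusters of every bounded convex domain $\Omega\subset\R^{2}$ obey the sharp concentration bounds known for smooth domains. These include $\norm{u}_{L^{\infty}}\lesssim\lambda^{1/2}\norm{u}_{L^{2}}$, the $L^{q}$ estimates of Smith and Sogge for all $q$, and Tataru's bound $\norm{u}_{L^{2}(\partial\Omega)}\lesssim\lambda^{1/3}\norm{u}_{L^{2}}$. The constants depend only on the inradius and the diameter. Following Tacy's work on normal velocity, we control concentration by bounding the momentum that crosses a curve. The argument is closed by a quartic inequality for the energy density, which holds on all surfaces of nonnegative curvature.
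\end{abstract}
\maketitle

Let $u$ be an $L^{2}$ normalised Neumann eigenfunction of a bounded domain $\Omega\subset\R^{2}$,
$$\begin{cases}
-\Delta u=\lambda^{2}u&\mbox{in}\;\Omega\\
\partial_{n}u=0&\mbox{on}\;\partial\Omega.\end{cases}$$
When $\partial\Omega$ is smooth we know how strongly $u$ can concentrate. Grieser \cite{Gr} showed that $\norm{u}_{L^{\infty}}\lesssim\lambda^{1/2}$. Smith and Sogge \cite{SS} obtained the full range of estimates
\begin{equation}\norm{u}_{L^{q}(\Omega)}\lesssim\lambda^{\delta(q)},\qquad\delta(q)=\begin{cases}\frac{2}{3}\left(\frac{1}{2}-\frac{1}{q}\right)&2\leq q\leq8\\
\frac{1}{2}-\frac{2}{q}&8\leq q\leq\infty.\end{cases}\label{SSest}\end{equation}
Tataru \cite{Tat} proved the trace bound
\begin{equation}\norm{u}_{L^{2}(\partial\Omega)}\lesssim\lambda^{1/3},\label{Tatest}\end{equation}
which was refined by Barnett, Hassell and Tacy \cite{BHT}. Blair \cite{Bl} treated $L^{q}$ norms on curves. The disc shows that \eqref{SSest} and \eqref{Tatest} are sharp.

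These results depend on the regularity of the boundary, and two classes of domains with corners have since been studied. Blair, Ford and Marzuola \cite{BFM} showed that polygons obey the estimates that hold on closed surfaces, with constants depending on the polygon. Christianson and Toth \cite{CT} proved for piecewise smooth convex domains that
\begin{equation}\norm{u}_{L^{2}(\Omega\cap B(x,\lambda^{-\alpha}))}\lesssim\lambda^{-\alpha/2},\qquad0\leq\alpha<1.\label{CTest}\end{equation}
A general convex curve may have a dense set of corners, and its curvature may be a singular continuous measure. As far as we know, the only bounds available up to the boundary in that generality are $\norm{u}_{L^{\infty}}\lesssim\lambda$ and $\norm{u}_{L^{2}(\partial\Omega)}\lesssim\lambda^{1/2}$, which come from the heat kernel and the trace inequality (see \cite{LY} and the pointwise bounds of Frank and Larson \cite{FL}). Do \eqref{SSest} and \eqref{Tatest} hold on every convex domain? We show that they do, and that \eqref{CTest} holds there too, with the endpoint $\alpha=1$ included.

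Our starting point is the principle behind Tacy's theorem \cite{Tacy}, which extends work of Christianson, Hassell and Toth \cite{CHT}. Commuting the operator with a cut off across a hypersurface produces a flux, and this flux bounds the mass on the hypersurface once that mass is weighted by the normal velocity. Think of $u$ as a family of billiard trajectories. The momentum crossing a segment is the density on the segment weighted by the square of the normal velocity. If this is bounded for all horizontal and vertical segments, then a square of side $r$ holds mass $O(r)$. Conservation of momentum bounds such a flux by the total pressure on the boundary. Classically the pressure is positive, so Rellich's identity bounds it however rough the convex wall may be.

For a Neumann eigenfunction the pressure is $u^{2}-\lambda^{-2}|\nabla u|^{2}$, which has no sign. We will see that the classical argument survives with an error $\lambda^{-1}\sup(u^{2}+\lambda^{-2}|\nabla u|^{2})$. This is as large as the quantity we want to estimate. To absorb it we use conservation of momentum a second time, with a vector field built from $u$ itself. This shows that the energy density cannot vary quickly, so that it can be large at a point only if it is large on a ball many wavelengths across.

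Let $e_{j}$ be a real orthonormal basis of Neumann eigenfunctions, with eigenvalues $\lambda_{j}^{2}$ in increasing order.

\begin{defin}\label{def:cluster}
A spectral cluster of frequency $\lambda\geq1$ is a function
$$u=\sum_{|\lambda_{j}-\lambda|\leq1}c_{j}e_{j}.$$
Its energy density is $\rho_{u}=|u|^{2}+\lambda^{-2}|\nabla u|^{2}$.
\end{defin}

After a translation and a dilation every bounded convex domain satisfies
\begin{equation}B(0,1)\subset\Omega\subset B(0,R)\label{normal}\end{equation}
for some $R$. Our main result is the following.

\begin{thm}\label{mainthm}
Let $\Omega\subset\R^{2}$ be a convex domain satisfying \eqref{normal}, and let $u$ be a Neumann spectral cluster of frequency $\lambda\geq1$ with $\norm{u}_{L^{2}(\Omega)}=1$. The following hold with constants depending only on $R$.
\begin{enumerate}
\item For all $x\in\overline{\Omega}$ and $r>0$,
$$\int_{\Omega\cap B(x,r)}\rho_{u}\lesssim r.$$
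\item For $2\leq q\leq\infty$ and $\delta(q)$ as in \eqref{SSest},
$$\norm{u}_{L^{q}(\Omega)}+\lambda^{-1}\norm{\nabla u}_{L^{q}(\Omega)}\lesssim\lambda^{\delta(q)}.$$
\item If $\mu$ is a Borel measure on $\overline{\Omega}$ with $\mu(B(x,r))\leq r$ for all $x$ and $r$, then
$$\norm{u}_{L^{q}(\mu)}\lesssim\begin{cases}\lambda^{1/3}&2\leq q\leq6\\ \lambda^{1/2-1/q}&6\leq q\leq\infty.\end{cases}$$
In particular \eqref{Tatest} holds.
\end{enumerate}
\end{thm}

\begin{remark}
Every exponent in Theorem \ref{mainthm} is attained on the disc. By duality, the case $q=\infty$ says that $\sum_{|\lambda_{j}-\lambda|\leq1}e_{j}(x)^{2}\lesssim\lambda$ for all $x\in\overline{\Omega}$. The proof is two dimensional, and we make no claim in higher dimensions.
\end{remark}

One half of the proof works on curved surfaces. There it gives the bound $\lambda^{1/2}$ up to a fourth root of a logarithm, with no upper bound on the curvature and no lower bound on the injectivity radius (compare Donnelly \cite{Don}). We do not know whether the logarithm is needed.

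\begin{thm}\label{curvedthm}
Let $M$ be a smooth compact connected surface with nonnegative Gauss curvature, diameter $d$ and area $|M|$, whose boundary is empty or convex. Let $u$ be a real $L^{2}$ normalised Neumann eigenfunction with eigenvalue $\lambda^{2}>0$. Then
\begin{equation}\int_{M}|\nabla\rho_{u}|^{2}\leq\frac{2\lambda^{2}}{|M|}\label{universal}\end{equation}
and, with an absolute constant $C$,
\begin{equation}\norm{u}_{L^{\infty}(M)}^{2}\leq C\frac{\lambda d}{|M|}\sqrt{\log(2+\lambda d)}.\label{curvedsup}\end{equation}
\end{thm}

Rudnick, Wigman and Yesha \cite{RWY} used \eqref{Tatest} to bound the gaps between Robin and Neumann eigenvalues of smooth domains. Theorem \ref{mainthm} gives the same order of growth on all convex domains.

\begin{cor}\label{robin}
Let $\Omega$ be as in Theorem \ref{mainthm} and let $\gamma>0$. Denote by $\lambda_{j}(\gamma)^{2}$ the eigenvalues of the form $\int_{\Omega}|\nabla u|^{2}+\gamma\int_{\partial\Omega}|u|^{2}$. For all sufficiently large $j$,
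$$0\leq\lambda_{j}(\gamma)^{2}-\lambda_{j}^{2}\lesssim\gamma\lambda_{j}^{2/3}.$$
\end{cor}

\begin{proof}
The lower bound follows from the min-max principle. Let $\lambda=\lambda_{j}\geq1$ and let $u$ be a normalised element of the span of the first $j$ Neumann eigenfunctions. Write $u=\sum_{0\leq k\leq\lambda}u_{k}$, where $u_{k}$ has frequencies in $(\lambda-k-1,\lambda-k]$. Then
$$\lambda\sum_{k}k\norm{u_{k}}_{L^{2}}^{2}\leq\lambda^{2}-\norm{\nabla u}_{L^{2}}^{2}.$$
Applying Theorem \ref{mainthm} to each $u_{k}$, followed by the Cauchy--Schwarz inequality, we get
$$\norm{u}_{L^{2}(\partial\Omega)}^{2}\lesssim\lambda^{2/3}+\lambda^{-1/3}\log(2+\lambda)\left(\lambda^{2}-\norm{\nabla u}_{L^{2}}^{2}\right).$$
So for large $\lambda$ the Robin form of $u$ is at most $\lambda^{2}+C\gamma\lambda^{2/3}$, and the min-max principle gives the upper bound.
\end{proof}

Several ingredients of the proof are borrowed. The density $\rho_{u}$ is the classical $P$-function \cite{Sp}. The bound on $\nabla\rho_{u}$ is a stationary analogue of the bilinear virial estimate of Planchon and Vega \cite{PV}. The idea of estimating the integral of the determinant of a divergence free tensor is central to the work of Serre \cite{Se}. Our way of doing so, by testing against the gradient of a potential and using Reilly's formula \cite{Re}, follows the proof of the almost-Schur lemma by De Lellis and Topping \cite{DT}. Vector field arguments at small scales were used for Neumann eigenfunctions in \cite{CT}.

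The paper has five sections. In Section \ref{sec:density} we introduce the momentum flux tensor and bound the gradient of the energy density. Section \ref{sec:flux} estimates the flux through segments. In Section \ref{sec:main} we combine the two estimates and prove Theorem \ref{mainthm}. Theorem \ref{curvedthm} is proved in Section \ref{sec:curved}, and Section \ref{sec:sharp} contains the examples that show sharpness.

\section{Variation of the energy density}\label{sec:density}

The first three lemmas hold on any smooth compact surface $(M,g)$ with Gauss curvature $K\geq0$ whose boundary has geodesic curvature $\kappa\geq0$. We write $n$ for the outward normal and $\norm{\cdot}_{q}$ for the $L^{q}$ norm on the whole surface. Integrals without a domain are taken over the whole surface.

Let $\lambda>0$, let $u$ be real and smooth with $\partial_{n}u=0$, and set $f=(\Delta+\lambda^{2})u$. The momentum flux tensor of $u$ is
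$$T=u^{2}g+Q,\qquad Q=\lambda^{-2}\left(2\,du\otimes du-|\nabla u|^{2}g\right).$$
The tensor $Q$ is trace free with eigenvalues $\pm\lambda^{-2}|\nabla u|^{2}$. Hence
$$\tr T=2u^{2},\qquad\det T=u^{4}-\lambda^{-4}|\nabla u|^{4}.$$
Differentiating gives the conservation law
\begin{equation}\dv T=F,\qquad F=2\lambda^{-2}f\nabla u.\label{conserve}\end{equation}
We also use the Lagrangian density
\begin{equation}L=\lambda^{-2}|\nabla u|^{2}-u^{2}=\lambda^{-2}\left(\tfrac{1}{2}\Delta(u^{2})-uf\right).\label{lagr}\end{equation}
For any unit vector $\nu$,
\begin{equation}T(\nu,\nu)=2\lambda^{-2}|\partial_{\nu}u|^{2}-L.\label{normalvel}\end{equation}
Thus, apart from $L$, the normal flux is a multiple of the square of the quantised normal velocity. On the boundary $Tn=\sigma n$, where $\sigma=-L$ is the pressure. For a vector field $X$ tangent to the boundary, \eqref{conserve} therefore gives
\begin{equation}\int T:\nabla X=-\int F\cdot X.\label{commutator}\end{equation}
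This is the integrated form of the commutator of $\Delta$ with $X$.

We will estimate
$$I=\int\det T$$
from below and from above. For a symmetric tensor $H$ let $H^{c}=(\tr H)g-H$ be its cofactor. Then $HH^{c}=(\det H)g$ and $(H^{c})^{2}=(\tr H)H^{c}-(\det H)g$. In this section convexity enters through the next lemma.

\begin{lem}\label{lem:det}
If $w$ is real and smooth with $\partial_{n}w=0$, then
$$\int|\nabla w|^{2k}\det\nabla^{2}w\geq0,\qquad k=0,1.$$
\end{lem}

\begin{proof}
Let $H=\nabla^{2}w$. The Ricci identity gives $\dv H^{c}=-K\nabla w$, and $\nabla|\nabla w|^{2}=2H\nabla w$. So
$$\dv\left(|\nabla w|^{2k}H^{c}\nabla w\right)=(2+2k)|\nabla w|^{2k}\det H-K|\nabla w|^{2k+2}.$$
Differentiating $\partial_{n}w=0$ along the boundary gives
\begin{equation}H(n,\nabla w)=-\kappa|\nabla w|^{2},\label{bdry}\end{equation}
so $H^{c}(n,\nabla w)=\kappa|\nabla w|^{2}$. By the divergence theorem,
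$$(2+2k)\int|\nabla w|^{2k}\det H=\int K|\nabla w|^{2k+2}+\int_{\partial M}\kappa|\nabla w|^{2k+2}\geq0.$$
\end{proof}

Although $\det T$ has no sign, its integral controls a square.

\begin{lem}\label{lem:lower}
With $P=|\nabla u|^{2}$ we have
$$\norm{\tfrac{1}{2}\lambda^{2}\nabla\rho_{u}-f\nabla u}_{2}^{2}\leq\tfrac{1}{2}\lambda^{6}I+\mathcal{R}_{1},$$
where
$$\mathcal{R}_{1}=\frac{1}{2}\int\left(-\lambda^{4}u^{3}f-6\lambda^{2}ufP+3f^{2}P+P\,\nabla u\cdot\nabla f\right).$$
\end{lem}

\begin{proof}
Let $H=\nabla^{2}u$. Since $\lambda^{2}u=f-\Delta u$,
$$\tfrac{1}{2}\lambda^{2}\nabla\rho_{u}=\lambda^{2}u\nabla u+H\nabla u=f\nabla u-H^{c}\nabla u.$$
Moreover
$$|H^{c}\nabla u|^{2}=\Delta u\,H^{c}(\nabla u,\nabla u)-P\det H=(\Delta u)^{2}P-\tfrac{1}{2}\Delta u\,\nabla u\cdot\nabla P-P\det H.$$
We integrate the middle term by parts and discard the last by Lemma \ref{lem:det}. This leaves
$$\norm{H^{c}\nabla u}_{2}^{2}\leq\frac{3}{2}\int(\Delta u)^{2}P+\frac{1}{2}\int P\,\nabla u\cdot\nabla\Delta u.$$
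Now substitute $\Delta u=f-\lambda^{2}u$ and use
$$3\int u^{2}P=-\int u^{3}\Delta u=\lambda^{2}\int u^{4}-\int u^{3}f.$$
The terms without $f$ add up to $\frac{1}{2}\lambda^{2}\int(\lambda^{4}u^{4}-P^{2})=\frac{1}{2}\lambda^{6}I$. The others add up to $\mathcal{R}_{1}$.
\end{proof}

For the upper bound let $\psi$ solve
$$\Delta\psi=u^{2}-m,\qquad\partial_{n}\psi=0,\qquad\int\psi=0,\qquad\text{where }m=\frac{\norm{u}_{2}^{2}}{|M|}.$$
Let $H_{0}=\nabla^{2}\psi-\frac{1}{2}(\Delta\psi)g$ be the trace free part of its Hessian, and set
$$E=Q+2H_{0},\qquad\mathcal{R}_{2}=\int F\cdot\nabla\psi.$$

\begin{lem}\label{lem:upper}
We have
$$I+\tfrac{1}{2}\norm{E}_{2}^{2}\leq\frac{\norm{u}_{2}^{4}}{|M|}-2\mathcal{R}_{2}.$$
\end{lem}

\begin{proof}
Since $\int u^{2}\Delta\psi=\norm{\Delta\psi}_{2}^{2}$, the identity \eqref{commutator} with $X=\nabla\psi$ reads
$$\int Q:H_{0}=-\norm{\Delta\psi}_{2}^{2}-\mathcal{R}_{2}.$$
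As $|H_{0}|^{2}=\frac{1}{2}(\Delta\psi)^{2}-2\det\nabla^{2}\psi$, Lemma \ref{lem:det} gives $\norm{H_{0}}_{2}^{2}\leq\frac{1}{2}\norm{\Delta\psi}_{2}^{2}$. Expanding the square,
$$\norm{E}_{2}^{2}\leq2\lambda^{-4}\int|\nabla u|^{4}-2\norm{\Delta\psi}_{2}^{2}-4\mathcal{R}_{2}.$$
Finally $\norm{\Delta\psi}_{2}^{2}=\int u^{4}-\norm{u}_{2}^{4}/|M|$.
\end{proof}

We now return to the plane. Until the last step of Section \ref{sec:main} we assume that $\Omega$ is a \emph{smooth} convex domain satisfying \eqref{normal}. Smoothness is used only to justify the calculations, and implied constants depend only on $R$. Such domains are uniformly Lipschitz, so the constants in the extension, Sobolev and Poincar\'e inequalities are uniform. For $x\in\overline{\Omega}$ and $0<r\leq2R$, convexity gives
\begin{equation}|\Omega\cap B(x,r)|\gtrsim r^{2},\qquad\operatorname{length}(\partial\Omega\cap B(x,r))\leq2\pi r.\label{geom}\end{equation}

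Fix $\lambda\geq1$. To leave room for approximating the domain we use a slightly wider spectral window. Let $\V$ be the set of real linear combinations $u$ of the $e_{j}$ with $|\lambda_{j}-\lambda|\leq2$ that satisfy $\norm{u}_{2}\leq1$. This is a compact set of smooth functions. For $u\in\V$,
\begin{equation}f=(\Delta+\lambda^{2})u\in8\lambda\V,\qquad\norm{\nabla u}_{2}\leq3\lambda,\qquad\norm{\rho_{u}}_{1}+\norm{F}_{1}\lesssim1.\label{basic}\end{equation}

\begin{thm}\label{thm:grad}
For all $u\in\V$ we have $\norm{\nabla\rho_{u}}_{2}\lesssim\lambda$.
\end{thm}

\begin{proof}
Let $D=\lambda^{-1}\sup_{v\in\V}\norm{\nabla\rho_{v}}_{2}$, which is finite. By Nash's inequality and \eqref{basic},
\begin{equation}\norm{\rho_{v}}_{2}^{2}\lesssim\norm{\rho_{v}}_{1}\left(\norm{\nabla\rho_{v}}_{2}+\norm{\rho_{v}}_{1}\right)\lesssim\lambda(1+D),\qquad v\in\V.\label{nash}\end{equation}
Fix $u\in\V$ and write $f=8\lambda v$ with $v\in\V$. Both $|f\nabla u|^{2}$ and the integrand of $\mathcal{R}_{1}$ are $O(\lambda^{5}(\rho_{u}^{2}+\rho_{v}^{2}))$. So Lemma \ref{lem:lower} gives
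\begin{equation}\tfrac{1}{4}\lambda^{-2}\norm{\nabla\rho_{u}}_{2}^{2}\leq I+C(1+D).\label{step1}\end{equation}

To estimate $\mathcal{R}_{2}$, put $f_{2}=(\Delta+\lambda^{2})f\in64\lambda^{2}\V$ and observe that
$$2f\nabla u=\nabla(fu)+(f\nabla u-u\nabla f),\qquad\dv(f\nabla u-u\nabla f)=f^{2}-uf_{2}.$$
Since $u$, $f$ and $\psi$ all satisfy the Neumann condition,
$$\mathcal{R}_{2}=-\lambda^{-2}\int fu\,\Delta\psi-\lambda^{-2}\int(f^{2}-uf_{2})\psi.$$
By \eqref{nash} this yields $|\mathcal{R}_{2}|\lesssim1+D+\norm{\psi}_{\infty}$.

We have $2\nabla^{2}\psi=E-Q+(\Delta\psi)g$, and therefore $\norm{\nabla^{2}\psi}_{1}\lesssim1+\norm{E}_{2}$. Also $\int\psi=0$ and $\int\partial_{i}\psi=-\int x_{i}\Delta\psi=O(1)$. The Poincar\'e inequality in $L^{1}$ and the two dimensional embedding $W^{2,1}(\Omega)\subset L^{\infty}(\Omega)$ now give $\norm{\psi}_{\infty}\lesssim1+\norm{E}_{2}$. Combining this with \eqref{step1} and Lemma \ref{lem:upper},
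$$\tfrac{1}{4}\lambda^{-2}\norm{\nabla\rho_{u}}_{2}^{2}+\tfrac{1}{2}\norm{E}_{2}^{2}\lesssim1+D+\norm{E}_{2}.$$
We absorb the last term and take the supremum over $u$. The result is $D^{2}\lesssim1+D$, so $D\lesssim1$.
\end{proof}

\section{Flux bounds on segments}\label{sec:flux}

Set
$$A=1+\lambda^{-1}\sup_{v\in\V}\norm{\rho_{v}}_{\infty}.$$
This number is finite, and our eventual aim is to show that $A\lesssim1$. Fix $u\in\V$. For an oriented curve $\Gamma\subset\overline{\Omega}$ with right hand unit normal $\nu$, the momentum crossing $\Gamma$ is the vector
$$\F(\Gamma)=\int_{\Gamma}T\nu\,ds.$$
We write $\F[x,y]$ for the flux through the segment from $x$ to $y$, and $\nu_{xy}$ for the normal of that segment. Let
$$\Phi=\sup_{x,y\in\overline{\Omega}}|\F[x,y]|.$$
We will show that $\Phi\lesssim A$.

By \eqref{conserve}, \eqref{basic} and the divergence theorem, the flux out of any convex subset of $\overline{\Omega}$ is $O(1)$. In particular
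\begin{equation}\F[x,y]=\F[x,z]+\F[z,y]+O(1),\qquad x,y,z\in\overline{\Omega},\label{triangle}\end{equation}
and if $\Gamma$ is an arc of $\partial\Omega$ running anticlockwise from $x$ to $y$, then
\begin{equation}\F[x,y]=\int_{\Gamma}\sigma n\,ds+O(1).\label{arc}\end{equation}

By \eqref{normalvel}, the normal component of the flux can be negative only because of $L$. We first show that $L$ is controlled once we average over a fan of segments.

\begin{lem}\label{lem:lagr}
Let $x\in\overline{\Omega}$. Suppose that $\omega$ is smooth on $\R^{2}\setminus\{x\}$ and that $|\nabla^{k}\omega(y)|\leq|y-x|^{-1-k}$ for $k=0,1,2$. Then
$$\left|\int_{\Omega}\omega L\right|\lesssim A.$$
\end{lem}

\begin{proof}
Use a smooth cut off at scale $\lambda^{-1}$ to write $\omega=\omega_{0}+\omega_{1}$, where $\omega_{0}$ is supported in $B(x,2\lambda^{-1})$ and $\omega_{1}$ vanishes on $B(x,\lambda^{-1})$. Since $|L|\leq\rho_{u}\leq\lambda A$ and $\norm{\omega_{0}}_{1}\lesssim\lambda^{-1}$, the contribution of $\omega_{0}$ is $O(A)$. By \eqref{lagr}, Green's formula and the Neumann condition,
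$$\lambda^{2}\int_{\Omega}\omega_{1}L=\frac{1}{2}\int_{\Omega}u^{2}\Delta\omega_{1}-\frac{1}{2}\int_{\partial\Omega}u^{2}\partial_{n}\omega_{1}-\int_{\Omega}\omega_{1}uf.$$
Each of $\int_{\Omega}|\Delta\omega_{1}|$, $\int_{\partial\Omega}|\nabla\omega_{1}|$ and $\norm{\omega_{1}}_{\infty}$ is $O(\lambda)$. For the second of these we use \eqref{geom}. As $u^{2}\leq\lambda A$ and $\norm{uf}_{1}\lesssim\lambda$, the right hand side is $O(\lambda^{2}A)$.
\end{proof}

The next lemma says that the normal flux through every segment is almost positive. The segment may be arbitrarily short, and it may lie arbitrarily close to the boundary.

\begin{lem}\label{lem:positive}
For $0<\epsilon\leq1/4$ and distinct $x,y\in\overline{\Omega}$,
$$\nu_{xy}\cdot\F[x,y]\geq-C\epsilon\Phi-C_{\epsilon}A,$$
where $C$ is absolute and $C_{\epsilon}$ depends only on $\epsilon$ and $R$.
\end{lem}

\begin{proof}
Let $\ell=|x-y|$ and $t=\epsilon\ell/(R+1)<1$. By convexity the ball
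$$B=(1-t)\frac{x+y}{2}+tB(0,1)$$
lies in $\Omega$, and all its points are within $\epsilon\ell$ of the midpoint of $[x,y]$. For $z\in B$ the normals $\nu_{xz}$ and $\nu_{zy}$ differ from $\nu_{xy}$ by $O(\epsilon)$. So by \eqref{triangle} and \eqref{normalvel},
\begin{align*}
\nu_{xy}\cdot\F[x,y]&\geq\nu_{xz}\cdot\F[x,z]+\nu_{zy}\cdot\F[z,y]-C\epsilon\Phi-C\\
&\geq-\int_{[x,z]}L\,ds-\int_{[z,y]}L\,ds-C\epsilon\Phi-C.
\end{align*}
We average in $z$ against a standard nonnegative bump function $\beta$ of integral one, translated and rescaled to be supported in $B$. In polar coordinates about $x$,
$$\int\beta(z)\int_{[x,z]}L\,ds\,dz=\int_{\Omega}\omega L,\qquad\omega(x+se)=\frac{1}{s}\int_{s}^{\infty}\beta(x+re)\,r\,dr,$$
where $s>0$ and $|e|=1$. The function $\beta$ is supported where $\ell/4\leq|z-x|\leq3\ell/4$ and satisfies $|\nabla^{k}\beta|\leq C_{\epsilon}\ell^{-2-k}$ for $k\leq2$. Hence $s\,\omega(x+se)$ depends only on $e$ when $s\leq\ell/4$, and vanishes when $s\geq3\ell/4$. It follows that $|\nabla^{k}\omega|\leq C_{\epsilon}s^{-1-k}$ for $k\leq2$. Lemma \ref{lem:lagr} bounds the average by $C_{\epsilon}A$. The same argument, centred at $y$, handles the other segment.
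\end{proof}

We can now carry out the classical argument with errors.

\begin{thm}\label{thm:flux}
We have $\Phi\lesssim A$. Consequently, for $x\in\overline{\Omega}$ and $r\geq\lambda^{-1}$,
\begin{equation}\int_{\Omega\cap B(x,r)}\rho_{u}\lesssim Ar.\label{morrey}\end{equation}
\end{thm}

\begin{proof}
Let $b=C\epsilon\Phi+C_{\epsilon}A$ be the error in Lemma \ref{lem:positive}. We may assume $b\geq1$. We will prove that $\Phi\lesssim b$ with a constant independent of $\epsilon$. Taking $\epsilon$ small then gives $\Phi\lesssim A$.

Parametrise $\partial\Omega$ anticlockwise by arc length $s\in[0,s_{0}]$. The angle $\theta(s)$ of the normal is continuous and nondecreasing, with total increase $2\pi$. Put
$$S(s)=\int_{0}^{s}\sigma\,ds',\qquad\Theta=\max S-\min S.$$
For a smooth function $\phi$ on $[s_{1},s_{2}]$, integration by parts gives
\begin{equation}\left|\int_{s_{1}}^{s_{2}}\phi\,dS-\phi(s_{2})\big(S(s_{2})-S(s_{1})\big)\right|\leq\Theta\Var\phi,\label{parts}\end{equation}
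where $\Var$ denotes total variation.

We first show that
\begin{equation}\Phi\lesssim\Theta+b.\label{PhiTheta}\end{equation}
Since $\Var n\leq2\pi$, it follows from \eqref{arc} and \eqref{parts} that $|\F[y,y']|\lesssim\Theta+1$ for all $y,y'\in\partial\Omega$. Fix $y'\in\partial\Omega$. Given $z\in\Omega$ and any unit vector $\nu$, choose $y\in\partial\Omega$ with $\nu_{zy}=\nu$. By \eqref{triangle} and Lemma \ref{lem:positive},
$$\nu\cdot\F[z,y']\geq\nu\cdot\F[z,y]-|\F[y,y']|-C\geq-b-C(\Theta+1).$$
As $\nu$ is arbitrary, $|\F[z,y']|\lesssim\Theta+b$. One more use of \eqref{triangle} gives \eqref{PhiTheta}.

Next we show that $S$ is almost increasing. Let $N\geq8$ be an integer and $\eta=2\pi/N$. Suppose $s_{1}<s_{2}$ and $\theta(s_{2})-\theta(s_{1})\leq\eta$. The normal $\nu$ of the chord of this arc equals $n(s_{*})$ for some $s_{*}\in[s_{1},s_{2}]$. The function $\phi=\nu\cdot n=\cos(\theta-\theta(s_{*}))$ satisfies $|1-\phi|\leq\eta^{2}/2$ and $\Var\phi\leq\eta^{2}/2$ on the arc. By \eqref{parts}, \eqref{arc} and Lemma \ref{lem:positive},
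$$S(s_{2})-S(s_{1})\geq\int_{s_{1}}^{s_{2}}\phi\,dS-\eta^{2}\Theta\geq-Cb-\eta^{2}\Theta.$$
Every subinterval of $[0,s_{0}]$ splits into at most $N$ such arcs. So for all $s_{1}<s_{2}$,
\begin{equation}S(s_{2})-S(s_{1})\geq-b',\qquad b'=CNb+2\pi\eta\Theta.\label{almostmono}\end{equation}

Finally we use Rellich's identity. The support function $p=x\cdot n$ satisfies $1\leq p\leq R$ and $\Var p\leq2\pi R$, since $|dp|\leq R\,d\theta$. By \eqref{conserve} and \eqref{basic},
$$\int_{0}^{s_{0}}p\,dS=\int_{\partial\Omega}T(x,n)\,ds=\int_{\Omega}(\tr T+x\cdot F)\lesssim1.$$
Let $S^{*}(s)=\max_{[0,s]}S$. This function is nondecreasing, $S^{*}(0)=0$, and $0\leq S^{*}-S\leq b'$ by \eqref{almostmono}. Integrating $p\,d(S^{*}-S)$ by parts,
$$S^{*}(s_{0})\leq\int_{0}^{s_{0}}p\,dS^{*}\leq\int_{0}^{s_{0}}p\,dS+(1+2\pi)Rb'.$$
Also $\min S\geq-b'$. Therefore
$$\Theta\lesssim1+b'\lesssim Nb+\eta\Theta.$$
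Choosing $N$ large in terms of $R$ gives $\Theta\lesssim b$. With \eqref{PhiTheta} this proves $\Phi\lesssim b$, and hence $\Phi\lesssim A$.

To deduce \eqref{morrey}, let $U$ be the intersection of $\Omega$ with the square of side $2r$ centred at $x$ and parallel to the axes. Its horizontal and vertical slices are segments. Integrating $T_{11}$ along the vertical slices and $T_{22}$ along the horizontal ones,
$$2\int_{U}u^{2}=\int_{U}(T_{11}+T_{22})\leq4r\Phi\lesssim Ar.$$
For the gradient, take a cut off $\chi$ equal to one on $B(x,r)$ and supported in $B(x,2r)$, with $|\nabla\chi|\lesssim r^{-1}\leq\lambda$. Pairing $(\Delta+\lambda^{2})u=f$ with $\chi^{2}u$ gives
$$\lambda^{-2}\int\chi^{2}|\nabla u|^{2}\lesssim\int_{\Omega\cap B(x,2r)}u^{2}+\lambda^{-2}\norm{uf}_{1}\lesssim Ar+\lambda^{-1}\lesssim Ar.$$
\end{proof}

\section{Concentration bounds}\label{sec:main}

Denote by $\rho_{u}(x;r)$ the average of $\rho_{u}$ over $\Omega\cap B(x,r)$. By \eqref{morrey} this average decays as $r$ grows, while Theorem \ref{thm:grad} limits how much it can change from one scale to the next. Together these facts bound $A$.

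We need two standard properties of the Neumann heat semigroup on a smooth convex domain. The first is the Gaussian bound of Li and Yau \cite{LY}. In view of \eqref{geom}, it says that the heat kernel satisfies
\begin{equation}p_{t}(x,y)\lesssim t^{-1}e^{-|x-y|^{2}/5t},\qquad0<t\leq1.\label{gauss}\end{equation}
The second is that
\begin{equation}|e^{t\Delta}w|^{2}\leq e^{t\Delta}|w|^{2},\qquad|\nabla e^{t\Delta}w|^{2}\leq e^{t\Delta}|\nabla w|^{2}.\label{heatgrad}\end{equation}
The gradient bound follows from the maximum principle, since $|\nabla e^{t\Delta}w|^{2}$ is a subsolution of the heat equation whose outward normal derivative is nonpositive by \eqref{bdry}.

\begin{prop}\label{prop:A}
We have $A\lesssim1$.
\end{prop}

\begin{proof}
Let $v\in\V$ and $x\in\overline{\Omega}$. The Poincar\'e inequality on the convex set $\Omega\cap B(x,2r)$, together with \eqref{geom} and Theorem \ref{thm:grad}, gives
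$$|\rho_{v}(x;r)-\rho_{v}(x;2r)|\lesssim\norm{\nabla\rho_{v}}_{2}\lesssim\lambda,\qquad r>0.$$
By \eqref{morrey} and \eqref{geom} we also have $\rho_{v}(x;r)\lesssim Ar^{-1}+1$ for $r\geq\lambda^{-1}$. Comparing the radii $r$ and $2^{k}r$, we obtain for every integer $k\geq1$
\begin{equation}\rho_{v}(x;r)\lesssim2^{-k}\lambda A+k\lambda,\qquad r\geq\lambda^{-1}.\label{averages}\end{equation}

Now let $u\in\V$ and $t=\lambda^{-2}$. Since $\lambda_{j}\leq3\lambda$ in our window, $u=e^{9}e^{t\Delta}v$ for some $v\in\V$. By \eqref{heatgrad} and \eqref{gauss},
$$\rho_{u}(x)\lesssim(e^{t\Delta}\rho_{v})(x)\lesssim\sup_{r\geq\lambda^{-1}}\rho_{v}(x;r).$$
Using \eqref{averages} and taking the supremum over $u$ and $x$, we find $A\leq C(2^{-k}A+k)$ with $C$ independent of $k$. It remains to choose $k$ so that $C2^{-k}\leq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We first prove the three estimates for $u\in\V$ on a smooth domain. By Proposition \ref{prop:A},
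\begin{equation}\norm{\rho_{u}}_{\infty}\lesssim\lambda.\label{sup}\end{equation}
Part (1) follows from \eqref{morrey} when $r\geq\lambda^{-1}$, and from \eqref{sup} when $r<\lambda^{-1}$.

For part (2) we use Hedberg's argument \cite{He}. Let $G$ be the Hardy--Littlewood maximal function of $|\nabla\rho_{u}|$, extended by zero outside $\Omega$. For $x\in\Omega$ and $0<r\leq1$, the potential estimate on convex sets \cite[Lemma 7.16]{GT} and \eqref{geom} give
$$|\rho_{u}(x)-\rho_{u}(x;r)|\lesssim\int_{\Omega\cap B(x,r)}\frac{|\nabla\rho_{u}(y)|}{|x-y|}\,dy\lesssim rG(x).$$
By part (1), $\rho_{u}(x;r)\lesssim r^{-1}$. The choice $r=(1+G(x))^{-1/2}$ yields $\rho_{u}^{2}\lesssim1+G$. So by the maximal theorem and Theorem \ref{thm:grad},
\begin{equation}\norm{\rho_{u}}_{4}^{4}\lesssim1+\norm{\nabla\rho_{u}}_{2}^{2}\lesssim\lambda^{2}.\label{L8}\end{equation}
This is part (2) for $q=8$. The other exponents follow by H\"older's inequality from the cases $q=2$, $8$ and $\infty$.

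For part (3) we use the inequality of Meyers and Ziemer \cite{MZ}. It states that $\int|w|\,d\mu\lesssim\norm{\nabla w}_{L^{1}(\R^{2})}$ for compactly supported Lipschitz functions $w$, whenever $\mu(B(x,r))\leq r$ for all balls. Applying it to an extension of $\rho_{u}^{3}$,
$$\int\rho_{u}^{3}\,d\mu\lesssim\norm{\rho_{u}}_{4}^{2}\norm{\nabla\rho_{u}}_{2}+\norm{\rho_{u}}_{3}^{3}\lesssim\lambda^{2}.$$
This is the case $q=6$. Smaller $q$ follow because $\mu$ has mass $O(1)$, and larger $q$ follow from \eqref{sup}.

Finally we remove the smoothness assumption. Let $\Omega$ be any convex domain satisfying \eqref{normal}, and choose smooth convex domains $\Omega_{k}$ with
$$\Omega\subset\Omega_{k}\subset(1+k^{-1})\Omega.$$
They satisfy \eqref{normal} with $2R$ in place of $R$. Let $e_{j,k}$ and $\lambda_{j,k}$ be their Neumann eigenfunctions and frequencies. Extending the eigenfunctions of $\Omega$ to $H^{1}(\R^{2})$ and using them in the min-max principle gives $\limsup_{k}\lambda_{j,k}\leq\lambda_{j}$. By \eqref{sup}, for each fixed $j$ the functions $e_{j,k}$ and their gradients are therefore bounded uniformly in $k$.

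Pass to a subsequence along which, for every $j$, the numbers $\lambda_{j,k}$ converge and the functions $e_{j,k}$ converge uniformly on $\overline{\Omega}$ and weakly in $H^{1}(\Omega)$. As $|\Omega_{k}\setminus\Omega|\to0$, the limits are orthonormal. Testing against functions in $H^{1}(\R^{2})$ shows that they are Neumann eigenfunctions of $\Omega$ with frequencies $\lim_{k}\lambda_{j,k}$. The min-max principle then forces $\lim_{k}\lambda_{j,k}=\lambda_{j}$. So the limits form an orthonormal basis of eigenfunctions, which we may take to be $e_{j}$. By interior elliptic regularity the gradients converge locally uniformly in $\Omega$.

Let $u=\sum c_{j}e_{j}$ be a real normalised cluster. For large $k$ the function $u_{k}=\sum c_{j}e_{j,k}$ belongs to the set $\V$ associated with $\Omega_{k}$, and so satisfies (1), (2) and (3) with constants independent of $k$. Parts (1) and (2) pass to the limit by Fatou's lemma and pointwise convergence, and part (3) by uniform convergence on $\overline{\Omega}$. A complex cluster is handled by taking real and imaginary parts. By \eqref{geom}, arc length on $\partial\Omega$ is a bounded multiple of a measure allowed in part (3), which gives \eqref{Tatest}.
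\end{proof}

\section{Curved surfaces}\label{sec:curved}

Section \ref{sec:flux} used straight segments and the addition of momenta at different points, so it is specific to the plane. Lemmas \ref{lem:lower} and \ref{lem:upper} used only the signs of the curvatures.

\begin{proof}[Proof of Theorem \ref{curvedthm}]
Here $f=0$, so $\mathcal{R}_{1}=\mathcal{R}_{2}=0$. Lemmas \ref{lem:lower} and \ref{lem:upper} give
$$\norm{\nabla\rho_{u}}_{2}^{2}\leq2\lambda^{2}I\leq\frac{2\lambda^{2}}{|M|},$$
which is \eqref{universal}.

For \eqref{curvedsup} we use two results of Li and Yau \cite{LY80,LY}, which hold under our hypotheses with absolute constants. The first nonzero frequency satisfies $\lambda_{*}\gtrsim d^{-1}$, and the heat kernel satisfies $p_{s}(x,x)\lesssim|B(x,\sqrt{s})|^{-1}$. By volume comparison,
$$p_{s}(x,x)\lesssim\frac{d^{2}}{s|M|},\qquad0<s\leq d^{2}.$$
For $s\geq d^{2}$ the spectral theorem gives $p_{s}(x,x)-|M|^{-1}\leq e^{-\lambda_{*}^{2}(s-d^{2})}p_{d^{2}}(x,x)$.

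Let $t=\lambda^{-2}$. The mean of $\rho_{u}$ is $2/|M|$. Expanding $\rho_{u}$ in eigenfunctions and applying the Cauchy--Schwarz inequality,
\begin{align*}
\left|e^{t\Delta}\rho_{u}(x)-\frac{2}{|M|}\right|^{2}&\leq\norm{\nabla\rho_{u}}_{2}^{2}\sum_{\lambda_{j}>0}\lambda_{j}^{-2}e^{-2t\lambda_{j}^{2}}e_{j}(x)^{2}\\
&=\norm{\nabla\rho_{u}}_{2}^{2}\int_{2t}^{\infty}\left(p_{s}(x,x)-\frac{1}{|M|}\right)ds\lesssim\frac{\lambda^{2}d^{2}}{|M|^{2}}\log(2+\lambda d).
\end{align*}
Since $u^{2}=e^{2}(e^{t\Delta}u)^{2}\leq e^{2}\,e^{t\Delta}\rho_{u}$ and $\lambda d\gtrsim1$, we obtain \eqref{curvedsup}.
\end{proof}

\section{Saturation and examples}\label{sec:sharp}

The first two examples are the familiar eigenfunctions of the unit disc. Between them they saturate every estimate in Theorem \ref{mainthm}. The third shows that the constant in \eqref{universal} cannot be lowered.

\begin{example}
Let $u$ be a normalised multiple of $J_{m}(\lambda r)\cos m\theta$, where $\lambda$ is the first positive zero of $J_{m}'$. Then $\lambda-m$ is comparable to $m^{1/3}$ as $m\to\infty$. Rellich's identity reads
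$$\left(1-\frac{m^{2}}{\lambda^{2}}\right)\int_{\partial\Omega}u^{2}=2,$$
so $\norm{u}_{L^{2}(\partial\Omega)}$ is comparable to $\lambda^{1/3}$. This saturates part (3) for $2\leq q\leq6$. Keeping only the angular derivative in $\int|\nabla u|^{2}=\lambda^{2}$ gives
$$\int(r^{-2}-1)u^{2}\leq\frac{\lambda^{2}}{m^{2}}-1\lesssim\lambda^{-2/3}.$$
So at least half of the mass lies within $O(\lambda^{-2/3})$ of the boundary. By H\"older's inequality $\norm{u}_{L^{q}}\gtrsim\lambda^{\frac{2}{3}(\frac{1}{2}-\frac{1}{q})}$, which saturates part (2) for $2\leq q\leq8$.
\end{example}

\begin{example}
Let $u$ be a normalised multiple of $J_{0}(\lambda r)$, where $J_{0}'(\lambda)=0$. The normalising factor is comparable to $\lambda^{1/2}$, so $|u|\gtrsim\lambda^{1/2}$ on $B(0,\lambda^{-1})$. This saturates part (2) for $q\geq8$. It also saturates part (3) for $q\geq6$, with $\mu$ a multiple of length on a diameter. By the asymptotics of $J_{0}$, the mass in $B(0,r)$ is comparable to $r$ for $\lambda^{-1}\leq r\leq1$. So part (1) is sharp at all these scales.
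\end{example}

\begin{example}
On the flat torus $(\R/2\pi\mathbb{Z})^{2}$ let $u=(2\pi)^{-1}(\cos x_{1}+\cos x_{2})$. Then $\lambda=1$, $\norm{u}_{L^{2}}=1$ and
$$\rho_{u}=\frac{1+\cos x_{1}\cos x_{2}}{2\pi^{2}},\qquad\int|\nabla\rho_{u}|^{2}=\frac{1}{2\pi^{2}}=\frac{2\lambda^{2}}{|M|}.$$
Thus equality holds in \eqref{universal}.
\end{example}

\end{document}
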